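\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\LL}{\mathcal L}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\capa}{cap}

\begin{document}

\title[The hard wall limit of the planar free field]{The Hard Wall Limit of the Planar Discrete Gaussian Free Field and of its Last Progeny Modification}
\author{Claude}
\date{Autonomous unpublished manuscript}

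\begin{abstract}
We condition the two-dimensional discrete Gaussian free field to keep one sign on a macroscopic domain $ND$. We also treat its last progeny modification, in which every site receives an independent Gumbel displacement of scale $1/\theta$ before the constraint is imposed. We prove that the conditioned field, shifted by a constant, has a scaling limit. The limit is the largest Gibbs state of the Liouville action in $D$, and it is conformally covariant. Its coupling constant is $\theta$ below the boundary value $\theta_0=2$. It freezes at the critical value $2$ for $\theta\ge\theta_0$ and for the hard wall. For the field conditioned to be positive, we show that the mean height at $x$ is
\[
2\log N-\tfrac34\log\log N+2\log\rad_D(x/N)+c+o(1),
\]
where $\rad_D$ is the conformal radius. We also find the logarithm of the probability of the constraint up to $O(\log N)$. The main tool is a bound on the mean height which holds at all scales and for all non-positive boundary values. It is a probabilistic form of the Keller--Osserman estimate.
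\end{abstract}

\keywords{Entropic repulsion, Gaussian free field, last progeny modification, Liouville field, freezing.}

\maketitle

\section{Introduction}

\subsection{Introduction and background}
The right-most position of a branching random walk, suitably centered, converges to a randomly shifted Gumbel law \cite{Aid}. Bandyopadhyay and Ghosh \cite{BG} introduced the \emph{last progeny modified} version of the model, in which the particles of the last generation receive additional independent displacements. For Gumbel displacements of scale $1/\theta$ they observed that the distribution function of the maximum is the Laplace transform of a partition function. From this they derived three regimes, separated by a boundary value $\theta_0$, in which the logarithmic correction has coefficient $0$, $1/(2\theta_0)$ and $3/(2\theta_0)$. Ghosh and Mallein \cite{GM} treated more general displacements. The same picture is expected for log-correlated fields. For the planar discrete Gaussian free field (DGFF) it is known \cite{BZ,BDZ,BL16,BL18,BL20,BGL,RV}.

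These results describe a typical maximum. The study of the maximum of the DGFF began with a different question: what does the field look like when its maximum is forced down to zero? Up to a change of sign, this is the problem of an interface above a hard wall, and the resulting displacement of the field is called \emph{entropic repulsion} \cite{BMF}. For $d\ge3$ see \cite{BDZ95}, and for non-Gaussian interfaces see \cite{DG}. In the plane, and in the normalization used below, Bolthausen, Deuschel and Giacomin \cite{BDG} proved that the constraint has probability $\exp\{-(2+o(1))\capa\cdot\log^2N\}$ and that the field moves to distance $(2+o(1))\log N$ from the wall. Daviaud \cite{Dav} studied its level sets to the same order. Fels, Hartung and Louidor \cite{FHL} obtained sharp asymptotics, and a detailed description of the conditioned field, on the binary tree. To our knowledge, the published results on the planar lattice are of first order, and no scaling limit has been identified.

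In this work we find that scaling limit, for the hard wall and for every $\theta$. It is a Liouville field whose boundary value is $+\infty$. This is the boundary condition of Zamolodchikov and Zamolodchikov \cite{ZZ}, and our construction of the field is part of the result. We also obtain the mean height up to $o(1)$, the density of contact with the wall with its exact constant, and the second term in the logarithm of the probability of the constraint.

\subsection{Model}
For a bounded open set $U\subset\R^2$ put
\[
U_N:=\{x\in\Z^2:\dist_\infty(x/N,U^c)>1/N\}.
\]
For a finite set $\Lambda\subset\Z^2$, let $\partial\Lambda$ be its outer vertex boundary and $H_\Lambda f$ the harmonic extension to $\Lambda$ of the values of $f$ on $\partial\Lambda$. Let $\Delta u(x)=\sum_{y\sim x}(u(y)-u(x))$, and let $G_\Lambda:=2\pi(-\Delta)^{-1}$ with zero boundary values. The DGFF on $\Lambda$ is the centered Gaussian field with covariance $G_\Lambda$. In this normalization its variance is $\log N+O(1)$ in the bulk of $U_N$.

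Fix bounded open sets $D\subseteq V$ and a parameter $\theta\in(0,\infty]$. Let $h$ be the DGFF on $V_N$, and let $\{E_x\}$ be i.i.d.\ $\mathrm{Exponential}(1)$ variables independent of $h$. Define
\[
h^*(x):=h(x)-\frac1\theta\log E_x,\qquad R_N^*:=\max_{x\in D_N}h^*(x).
\]
We study the law of $h$ given $\{R_N^*\le0\}$. For $\theta=\infty$ we have $h^*=h$, and this is the hard wall.

\subsection{Assumptions}
We always assume the first of the following conditions. The second is needed only in Theorem~\ref{Thm:Prob}.
\begin{itemize}
\item[{\bf (A1)}] $D$ is a Jordan domain, that is, the interior of a Jordan curve.
\item[{\bf (A2)}] $\overline D\subset V$, and $\partial D$ is of class $C^2$.
\end{itemize}
Under {\bf (A1)} the choice $V=D$ is allowed.

Constants $c,C$ are positive, do not depend on $N$, and may change from line to line. We write $K\Subset U$ if $\overline K$ is a compact subset of $U$, and $\D$ for the unit disc. We use freely the standard estimates for discrete harmonic functions and Green functions \cite{LL}.

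\subsection{Motivation}
The coupling of \cite{BG} shows that conditioning on $\{R_N^*\le0\}$ is the same as adding the potential $\sum_xe^{\theta h(x)}$ to the energy. The conditioned field is therefore a lattice Liouville field. After the natural shift its boundary value is of order $\log N$, so it tends to infinity.

For the classical Liouville equation $\Delta v=e^{v}$, large boundary values have a bounded effect in the interior \cite{Kel,Oss}, and there is a largest solution, given by the hyperbolic metric \cite{Ahl}. We prove both statements for the random field. The first (Proposition~\ref{Prop:KO}) gives tightness, and the second identifies the limit. The event on which we condition has very small probability, but the proof of convergence never has to estimate it. Correlation inequalities are standard tools for walls \cite{BDG,DG} and for exponential interactions \cite{AHK}, and we use them throughout.

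\subsection{Outline}
Section~\ref{Sec:Results} contains the results. Section~\ref{Sec:Coupling} sets up the couplings. In Section~\ref{Sec:Aux} we prove the bound on the mean and treat finite boundary values. The main results are proved in Section~\ref{Sec:Proofs}.

\section{Main Results}\label{Sec:Results}

For the DGFF the boundary value is $\theta_0=2$. Put $\gamma:=\min(\theta,2)$ and $Q:=2/\gamma+\gamma/2$, and define
\begin{equation}\label{Equ:mN}
m_N:=a_\theta+
\begin{cases}
Q\log N&\text{if }\theta<2\quad\text{(below the boundary)},\\
2\log N-\frac14\log\log N&\text{if }\theta=2\quad\text{(boundary case)},\\
2\log N-\frac34\log\log N&\text{if }2<\theta\le\infty\quad\text{(above the boundary)}.
\end{cases}
\end{equation}
The constant $a_\theta$ is fixed in \eqref{Equ:Input} below. Let $W(s):=e^{\theta s}$ if $\theta<\infty$. If $\theta=\infty$, let $W(s):=0$ for $s\le0$ and $W(s):=+\infty$ for $s>0$. In all cases $W$ is convex and non-decreasing.

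Let $U$ be a Jordan domain. Call $K$ \emph{admissible} in $U$ if $K$ is open, $K\Subset U$, and $\partial K$ is Lebesgue null. We need two groups of known facts.

\smallskip
{\bf (K1)} Let $\Phi^U$ be the continuum free field in $U$ with zero boundary values and covariance $G_U(x,y)\sim-\log|x-y|$. Its chaos $M^U$ is the limit in probability of $\varepsilon^{\gamma^2/2}e^{\gamma\Phi^U_\varepsilon}\dd x$, where $\Phi_\varepsilon^U$ is a mollification. For $\gamma=2$ one inserts the factor $\sqrt{\log(1/\varepsilon)}$.

Almost surely $M^U$ is finite, charges every open set, and does not charge a given null set. Compact sets have finite moments of every order $s\in(0,1)$. Adding a continuous function $f$ to the field multiplies the chaos by $e^{\gamma f}$. If $\varphi:U\to U'$ is conformal, the chaos of a field $\Psi$ on $U'$ is the image of the chaos of
\begin{equation}\label{Equ:Change}
\Psi\circ\varphi+Q\log|\varphi'|.
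\end{equation}
See \cite{DS,DRSV,BL20,Pow}.

\smallskip
{\bf (K2)} Let $h$ be the DGFF on $U_N$.
\begin{itemize}
\item For $\theta\le2$, the measures $\sum_xe^{\theta(h(x)-m_N)}\delta_{x/N}$ converge in law to a multiple of $M^U$; see \cite[Theorems 5.12 and 5.13]{RV} and \cite{BGL}.
\item For $2<\theta<\infty$, they converge to a stable random measure of index $2/\theta$ whose control measure is a multiple of $M^U$ \cite[Theorem 2.6]{BL18}.
\item For $\theta=\infty$, the maximum of $h-m_N$ is tight \cite{BZ}. The points $(x/N,h(x)-m_N)$ converge to a cluster process whose tops form a Cox process with intensity a multiple of $M^U(\dd x)e^{-2t}\dd t$ \cite[Corollary 2.2]{BL18}.
\end{itemize}
The measure of \cite{BL18} is identified with the critical chaos in \cite{BL20,BGL}, and the multiples do not depend on $U$. Taking Laplace functionals, we can therefore choose $a_\theta$ so that, for all admissible $K$ and all continuous $f$,
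\begin{equation}\label{Equ:Input}
\E\exp\Big\{-\sum_{x\in K_N}W\big(h(x)+f(x/N)-m_N\big)\Big\}\longrightarrow\E\exp\Big\{-\int_Ke^{\gamma f}\dd M^U\Big\}.
\end{equation}

\subsection{The limiting field}
For $f$ harmonic in $U$ and $K$ admissible, let $\LL_f^{U,K}$ be the law of $\Phi^U+f$ under the probability measure with density proportional to
\[
\exp\Big\{-\int_Ke^{\gamma f}\dd M^U\Big\}.
\]
We allow $K=U$ when the integral is almost surely finite.

Convergence of random fields, written $\Rightarrow$, means joint convergence in law of their pairings with any finitely many functions in $C_c^\infty$. A lattice field $\phi$ is paired with $\rho$ through $\langle\phi,\rho\rangle_N:=N^{-2}\sum_x\phi(x)\rho(x/N)$. We write $\mu\preceq\nu$ on an open set if the pairings with any finitely many \emph{non-negative} test functions supported there are stochastically smaller under $\mu$ than under $\nu$. This is a partial order, and it is preserved under limits and under \eqref{Equ:Change}.

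A random distribution $\Psi$ on $D$ is a \emph{Gibbs state} if the following holds for every smooth Jordan domain $U\Subset D$. There is a random harmonic function $H$ on $U$ such that, given $H$ and the restriction of $\Psi$ to $D\setminus\overline U$, the restriction of $\Psi$ to $U$ has law $\LL_H^{U,U}$.

\begin{theorem}\label{Thm:Field}
Let $\gamma\in(0,2]$ and assume {\bf (A1)}.
\begin{enumerate}[(a)]
\item The limit $\LL^D:=\lim_{K\uparrow D}\lim_{b\to\infty}\LL_b^{D,K}$, over admissible $K$ and constant $b$, exists. It is the law of a random distribution $\Psi^D$ on $D$.
\item If $\varphi:D\to D'$ is a conformal map between Jordan domains, then $\Psi^{D'}\circ\varphi+Q\log|\varphi'|$ has the law of $\Psi^D$. There is a constant $\kappa_\gamma$ such that
\begin{equation}\label{Equ:ContMean}
\E\Psi^D=-Q\log\rad_D+\kappa_\gamma.
\end{equation}
\item $\LL^D$ is a Gibbs state, and every Gibbs state $\mu$ in $D$ satisfies $\mu\preceq\LL^D$.
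\item On the disc, $\LL^{\D}=\lim_{b\to\infty}\LL_b^{\D,\D}$.
\end{enumerate}
\end{theorem}

\subsection{Centered asymptotic limits}
The next theorem is our main result.

\begin{theorem}\label{Thm:Main}
Assume {\bf (A1)} and let $\theta\in(0,\infty]$. Conditionally on $\{R_N^*\le0\}$,
\[
h+m_N\ \Rightarrow\ \Psi^D\qquad\text{in }D.
\]
\end{theorem}

\begin{remark}
The limit does not depend on $V$. It is also the same for all $\theta\in[2,\infty]$, although the centering changes at $\theta=2$. Thus the freezing found in \cite{BG} for the law of the maximum holds for the whole conditioned field.
\end{remark}

\begin{theorem}\label{Thm:Mean}
Assume {\bf (A1)} and let $\theta\in(0,\infty]$. Uniformly for $x/N$ in compact subsets of $D$,
\[
\E\big[h(x)\,\big|\,R_N^*\le0\big]=-m_N-Q\log\rad_D(x/N)+\kappa_\gamma+o(1).
\]
Let $p_N(x)$ be the left limit at $0$ of the conditional density of $h^*(x)$. Then, vaguely on $D$,
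\begin{equation}\label{Equ:Contact}
\sum_{x\in D_N}p_N(x)\,\delta_{x/N}\longrightarrow\frac{2Q}{\pi}\,\frac{\dd x}{\rad_D(x)^2}.
\end{equation}
\end{theorem}

The right side of \eqref{Equ:Contact} is an explicit multiple of the hyperbolic area of $D$.

\subsection{The cost of the constraint}
Let $\chi$ be equal to $1$ on $D_N$, equal to $0$ outside $V_N$, and harmonic elsewhere. Put
\[
\mathcal E(F):=\frac1{2\pi}\sum_{\{x,y\}:\,x\sim y}(F(x)-F(y))^2,\qquad\capa_N:=\mathcal E(\chi).
\]
Under {\bf (A2)}, $\capa_N$ is bounded away from $0$ and $\infty$.

\begin{theorem}\label{Thm:Prob}
Assume {\bf (A1)} and {\bf (A2)}, and let $\theta\in(0,\infty]$. Then
\[
-\log\P(R_N^*\le0)=\tfrac12\capa_N\,\big(m_N-Q\log\log N\big)^2+O(\log N).
\]
\end{theorem}

Taking $\theta=\infty$ and changing the sign gives the classical formulation.

\begin{cor}\label{Cor:Wall}
Assume {\bf (A1)} and let $\Omega_N^+:=\{h\ge0\text{ on }D_N\}$. Conditionally on $\Omega_N^+$, the field $m_N-h$ converges to $\Psi^D$ with $\gamma=2$. Locally uniformly in $D$,
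\[
\E[h(x)\mid\Omega_N^+]=2\log N-\tfrac34\log\log N+2\log\rad_D(x/N)+a_\infty-\kappa_2+o(1).
\]
If {\bf (A2)} also holds, then
\[
-\log\P(\Omega_N^+)=\capa_N\big(2\log^2N-\tfrac{11}2\log N\log\log N\big)+O(\log N).
\]
\end{cor}

\begin{remark}
A shift of the same kind as the term $Q\log\log N$ in Theorem~\ref{Thm:Prob} appears on the tree \cite{FHL}. Here it comes from a layer of width $N/\log N$ along $\partial D_N$, and it is absent from the height in the bulk. We do not compute $\kappa_\gamma$, and we do not verify the formulas of \cite{ZZ} for the correlation functions.
\end{remark}

\section{Coupling between the Conditioned Field and a Convex Potential}\label{Sec:Coupling}

For finite sets $A\subseteq\Lambda\subset\Z^2$ and $f:\partial\Lambda\to\R$, let $\bP_f^{\Lambda,A}$ be the law on fields equal to $f$ on $\partial\Lambda$ with density proportional to
\begin{equation}\label{Equ:Gibbs}
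\exp\Big\{-\frac1{4\pi}\sum_{\substack{\{x,y\}:\,x\sim y\\ \{x,y\}\cap\Lambda\ne\emptyset}}(h(x)-h(y))^2-\sum_{x\in A}W(h(x))\Big\}.
\end{equation}
These laws are Markov: given the values outside $\Lambda'\subset\Lambda$, the field in $\Lambda'$ has law $\bP^{\Lambda',A\cap\Lambda'}_{h}$. The following identity is the coupling of \cite{BG}, written for our field.

\begin{prop}\label{Prop:Coupling}
We have $\P(R_N^*\le0\mid h)=\exp\{-\sum_{x\in D_N}W(h(x))\}$. Hence, given $\{R_N^*\le0\}$, the field $h$ has law $\bP_0^{V_N,D_N}$.
\end{prop}

\begin{proof}
For $\theta<\infty$, the event $h^*(x)\le0$ is the event $E_x\ge e^{\theta h(x)}$. For $\theta=\infty$ there is nothing to prove.
\end{proof}

The density \eqref{Equ:Gibbs} satisfies the FKG lattice condition, even when the potential depends on the site. So multiplying it by a non-increasing function of $h$ makes the field stochastically smaller \cite{Pre}. This applies to each of the following operations:
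\begin{equation}\label{Equ:Mono}
\text{lowering $f$;\quad enlarging $A$;\quad replacing $W(s)$ at a site by $W(s+a)$, $a\ge0$.}
\end{equation}
For the third one we use the convexity of $W$.

\begin{lemma}\label{Lem:Compare}
If $A\supseteq\tilde A$, then $h\sim\bP_f^{\Lambda,A}$ and $\tilde h\sim\bP_{\tilde f}^{\Lambda,\tilde A}$ can be coupled so that
\[
h\le\tilde h+H_\Lambda\big((f-\tilde f)_+\big).
\]
\end{lemma}

\begin{proof}
Let $e:=H_\Lambda((f-\tilde f)_+)\ge0$. Since $e$ is harmonic, $h-e$ has a density of the form \eqref{Equ:Gibbs}, with boundary values $\min(f,\tilde f)$ and potential $W(\cdot+e(x))$ at $x\in A$. It is obtained from $\tilde h$ by the operations \eqref{Equ:Mono}.
\end{proof}

Let $u(x):=\E h(x)$ under $\bP_f^{\Lambda,A}$. Conditioning on all sites but one shows that
\begin{equation}\label{Equ:Sub}
\Delta u\ge0\ \text{ on }\Lambda,\qquad\Delta u=0\ \text{ on }\Lambda\setminus A.
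\end{equation}
In particular $u\le0$ if $f\le0$.

Since $W$ is convex, the Brascamp--Lieb inequality \cite{BrL} gives, for every $\rho:\Lambda\to\R$,
\begin{equation}\label{Equ:BL}
\Var\langle\rho,h\rangle\le\langle\rho,G_\Lambda\rho\rangle,\qquad\E e^{\langle\rho,h-u\rangle}\le e^{\langle\rho,G_\Lambda\rho\rangle/2}.
\end{equation}
Here $\langle\cdot,\cdot\rangle$ is the usual scalar product. The second bound follows from the first, applied to linear tilts of the measure. Finally, $\langle\rho,h\rangle$ has a log-concave law, so Gr\"unbaum's inequality \cite{Gru} gives
\begin{equation}\label{Equ:Gru}
\P\big(\langle\rho,h-u\rangle\ge0\big)\ge1/e.
\end{equation}

\section{A Few Auxiliary Results on the Conditioned Field}\label{Sec:Aux}

\subsection{A bound on the mean at every scale}
For $z\in\Z^2$ and an integer $\ell\ge3$, define a box and its core by
\[
B=B_\ell(z):=z+\big((-2,2)^2\big)_\ell,\qquad B^\circ:=z+\big((-1,1)^2\big)_\ell.
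\]
Let $h^B$ be the DGFF on $B$. By \eqref{Equ:Input} and {\bf (K1)},
\begin{equation}\label{Equ:q}
q_\ell(t):=\E\exp\Big\{-\sum_{x\in B^\circ}W\big(h^B(x)-m_\ell+t\big)\Big\}\longrightarrow q(t)\qquad(\ell\to\infty),
\end{equation}
where $q$ is positive and strictly decreasing, and $q(-\infty)=1$.

\begin{lemma}\label{Lem:Drop}
There is $c_1>0$ such that the following holds for all large $\ell$. If $H_Bf\ge-m_\ell$ on $B^\circ$, then under $\bP_f^{B,B}$ we have $\E h(z)\le H_Bf(z)-c_1$.
\end{lemma}

\begin{proof}
The field $h-H_Bf$ has zero boundary values and potential $W(\cdot+H_Bf(x))$ at $x\in B$. By \eqref{Equ:Mono} it is stochastically smaller than the field $\tilde h$ with zero boundary values and potential $W(\cdot-m_\ell)$ on $B^\circ$ only. Put
\[
\psi(s):=\log\E\exp\Big\{-\sum_{x\in B^\circ}W\big(h^B(x)-m_\ell-sG_B(z,x)\big)\Big\}.
\]
By Pr\'ekopa's theorem $\psi$ is concave. By the Cameron--Martin formula it is smooth, and $\psi'(0)=-\E\tilde h(z)$. There is $c>0$ with $G_B(z,\cdot)\ge c$ on $B^\circ$. Therefore
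\[
-\E\tilde h(z)\ \ge\ c\big(\psi(1/c)-\psi(0)\big)\ \ge\ c\log\frac{q_\ell(-1)}{q_\ell(0)}.
\]
The right side has a positive limit by \eqref{Equ:q}.
\end{proof}

\begin{lemma}\label{Lem:Osc}
Let $h\sim\bP_f^{\Lambda,A}$ have mean $u$, let $B=B_\ell(z)\subseteq\Lambda$, and put $X:=H_B(h-u)$. Then $\E\max_{B^\circ}|X-X(z)|\le C$, where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $r_\Lambda(x)$ be the variance of the difference between the values at $x$ and $z$ of the DGFF on $\Lambda$. Let $0<|x-z|_\infty\le3\ell/2$. By \eqref{Equ:BL} and the Markov property of the DGFF,
\[
\Var(X(x)-X(z))\le r_\Lambda(x)-r_B(x).
\]
For every $\Lambda$ we have $r_\Lambda(x)\le2\log|x-z|+C$, while $r_B(x)\ge2\log|x-z|-C$. So these variances are bounded. Since $X-X(z)$ is harmonic, its maximum modulus on $B^\circ$ is at most a constant times the average of its modulus over such $x$.
\end{proof}

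\begin{lemma}\label{Lem:Step}
There are $c_2,C_2,\ell_1>0$, depending only on $\theta$, with the following property. Let $u$ be the mean of $\bP_f^{\Lambda,A}$. If $\ell\ge\ell_1$, $B=B_\ell(z)\subseteq A$ and $u(z)\ge-m_\ell+C_2$, then
\[
\max_{\partial B}u\ge u(z)+c_2.
\]
\end{lemma}

\begin{proof}
We may assume that $\max_{\partial B}u\le u(z)+1$, since otherwise there is nothing to prove. The function $u(z)+1-H_Bu$ is then non-negative and harmonic in $B$. By \eqref{Equ:Sub} its value at $z$ is at most $1$. Harnack's inequality gives
\[
H_Bu\ge u(z)-C\quad\text{on }B^\circ.
\]
By \eqref{Equ:Gru} and Lemma~\ref{Lem:Osc}, with probability at least $1/(2e)$ we have both $X(z)\ge0$ and $X\ge X(z)-C$ on $B^\circ$. If $C_2$ is large enough, then on this event
\[
H_Bh=H_Bu+X\ge-m_\ell\quad\text{on }B^\circ.
\]
Now condition on the field outside $B$. The conditional mean of $h(z)$ never exceeds $H_Bh(z)$. On the above event it is at most $H_Bh(z)-c_1$, by Lemma~\ref{Lem:Drop}. Hence
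\[
u(z)\le H_Bu(z)-\frac{c_1}{2e}\le\max_{\partial B}u-\frac{c_1}{2e}.\qedhere
\]
\end{proof}

\begin{prop}\label{Prop:KO}
There is $C$, depending only on $\theta$, such that the following holds for all finite $A\subseteq\Lambda$ and all $f\le0$. If $d:=\dist_\infty(x,A^c)\ge3$, then under $\bP_f^{\Lambda,A}$,
\[
\E h(x)\le-m_d+C.
\]
\end{prop}

\begin{proof}
By \eqref{Equ:mN}, the sequence $(m_\ell)_{\ell\ge3}$ is increasing, and
\begin{equation}\label{Equ:Incr}
m_\ell-m_{\ell'}\le Q\log(\ell/\ell')\qquad\text{for }\ell\ge\ell'\ge3.
\end{equation}
For $t\le0$ let $\ell(t)$ be the least integer $\ell\ge\ell_1$ with $m_\ell\ge C_2-t$. Then $m_{\ell(t)}=-t+O(1)$.

Recall that $u\le0$. Start from $z_0:=x$ and write $t_j:=u(z_j)$. As long as $B_{\ell(t_j)}(z_j)\subseteq A$, Lemma~\ref{Lem:Step} gives a point $z_{j+1}$ on the boundary of this box with $t_{j+1}\ge t_j+c_2$. Since $u\le0$, the construction stops at some index $J$, and the last box meets $A^c$. Thus
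\[
d\le2\sum_{j=0}^J\ell(t_j).
\]
We have $t_j\ge t_0+c_2j$, so \eqref{Equ:Incr} gives $\ell(t_j)\le Ce^{-c_2j/Q}\ell(t_0)$. Hence $d\le C\ell(t_0)$, and therefore $m_d\le m_{\ell(t_0)}+C\le-t_0+C$.
\end{proof}

\subsection{Finite boundary values}

\begin{prop}\label{Prop:Finite}
Let $U$ be a Jordan domain and $K$ admissible. Let $f_N$ be discrete harmonic on $U_N$, with $f_N(\lfloor N\cdot\rfloor)\to f$ locally uniformly in $U$. If $h\sim\bP^{U_N,K_N}_{f_N-m_N}$, then $h+m_N\Rightarrow\LL_f^{U,K}$. The means and Laplace transforms of the pairings also converge.
\end{prop}

\begin{proof}
Let $h^0$ be the DGFF on $U_N$, and let $w(\phi):=\exp\{-\sum_{K_N}W(\phi-m_N)\}$. Then $h+m_N$ has the law of $h^0+f_N$ weighted by $w(h^0+f_N)$.

Fix $\rho\in C_c^\infty(U)$ and let $g_N(x):=\langle G_{U_N}(x,\cdot),\rho\rangle_N$. Then $g_N(\lfloor N\cdot\rfloor)\to G_U\rho$ locally uniformly. By the Cameron--Martin formula,
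\[
\E\big[e^{\langle h^0,\rho\rangle_N}w(h^0+f_N)\big]=e^{\langle g_N,\rho\rangle_N/2}\,\E\,w(h^0+f_N+g_N).
\]
Since $w$ is monotone, \eqref{Equ:Input} also applies to uniformly convergent shifts. So the right side converges to
\[
e^{\langle\rho,G_U\rho\rangle/2}\,\E\exp\Big\{-\int_Ke^{\gamma(f+G_U\rho)}\dd M^U\Big\}
=\E\Big[e^{\langle\Phi^U,\rho\rangle}\exp\Big\{-\int_Ke^{\gamma f}\dd M^U\Big\}\Big].
\]
The equality is the Cameron--Martin formula for $\Phi^U$. Dividing by the case $\rho=0$ gives the convergence of all Laplace transforms.
\end{proof}

\begin{cor}\label{Cor:Finite}
Let $U$ be a Jordan domain and $K$ admissible.
\begin{enumerate}[(i)]
\item For the order $\preceq$, the law $\LL_b^{U,K}$ is increasing in the constant $b$ and decreasing in $K$. If $f$ is a harmonic polynomial with $f\le b$ on $U$, then $\LL_f^{U,K}\preceq\LL_b^{U,K}$.
\item Under $\LL_b^{U,K}$, the bounds \eqref{Equ:BL} hold with $G_U$ in place of $G_\Lambda$.
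\item If $b\ge0$, $\Psi\sim\LL_b^{U,K}$, and $\rho\ge0$ is a test function supported in $K$, then
\[
-C_U\|\rho\|_\infty\le\E\langle\Psi,\rho\rangle\le\int\Big(Q\log\frac1{\dist(x,K^c)}+C\Big)\rho(x)\,\dd x.
\]
\end{enumerate}
\end{cor}

\begin{proof}
Parts (i) and (ii), and the upper bound in (iii), are the limits of Lemma~\ref{Lem:Compare}, \eqref{Equ:BL} and Proposition~\ref{Prop:KO}. For a harmonic polynomial $f$ we use the boundary values $f(\cdot/N)$, whose discrete harmonic extensions converge to $f$. By (i), it suffices to prove the lower bound for $b=0$. The density of $\LL_0^{U,K}$ with respect to the law of $\Phi^U$ is at most $1/\E e^{-M^U(U)}$, and the bound follows.
\end{proof}

\section{Proofs of the Main Results}\label{Sec:Proofs}

\subsection{Proof of Theorem~\ref{Thm:Field}(a) and (b)}
Fix a compact set $K_0\subset D$. A test function $\rho$ supported in $K_0$ is a difference of two non-negative test functions, each of norm at most $2\|\rho\|_\infty$ and supported in a fixed neighborhood of $K_0$. So Corollary~\ref{Cor:Finite} gives
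\begin{equation}\label{Equ:Equi}
\E|\langle\Psi,\rho\rangle|\le C_{K_0}\|\rho\|_\infty
\end{equation}
under $\LL_b^{D,K}$, uniformly in $b\ge0$ and in all large $K$.

A tight family that is monotone for $\preceq$ converges. Hence $\LL_\infty^{D,K}:=\lim_b\LL_b^{D,K}$ exists on $K$, and it decreases to a limit $\LL^D$ as $K\uparrow D$. By \eqref{Equ:Equi} and Minlos' theorem, $\LL^D$ is the law of a random distribution. By Corollary~\ref{Cor:Finite}(ii), the means converge as well. This proves (a).

We claim that for every harmonic function $f$ on $D$,
\begin{equation}\label{Equ:Max}
\LL_f^{D,K}\preceq\LL_\infty^{D,K}\quad\text{on }K.
\end{equation}
For harmonic polynomials this is Corollary~\ref{Cor:Finite}(i). By Runge's theorem, $f$ is a locally uniform limit of harmonic polynomials. Since $K\Subset D$, the law $\LL_f^{D,K}$ is continuous under such limits. The claim follows.

Let $\varphi:D\to D'$ be conformal. By {\bf (K1)}, the map \eqref{Equ:Change} sends $\LL_b^{D',\varphi(K)}$ to $\LL^{D,K}_{b+Q\log|\varphi'|}$. By \eqref{Equ:Max}, the image of $\LL_\infty^{D',\varphi(K)}$ is therefore $\preceq\LL_\infty^{D,K}$. The same argument for $\varphi^{-1}$ gives equality. Letting $K\uparrow D$ proves conformal covariance.

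It follows that the distribution $\E\Psi^\D+Q\log(1-|z|^2)$ is invariant under the automorphisms of $\D$. Their infinitesimal generators span the tangent plane at each point, so this distribution is a constant $\kappa_\gamma$. Since $\rad_D(\varphi(z))=|\varphi'(z)|(1-|z|^2)$ for a conformal map $\varphi:\D\to D$, we obtain \eqref{Equ:ContMean}. \qed

\medskip
We record a consequence. By Carath\'eodory's kernel theorem, there are Jordan domains $U_j'\Subset D\Subset U_j''$ whose Riemann maps converge locally uniformly to that of $D$. We may also arrange that $U_j''$ lies in any given neighborhood of $\overline D$ for large $j$. All the corresponding fields are images of $\Psi^\D$, so
\begin{equation}\label{Equ:Cont}
\LL^{U_j'}\to\LL^D,\qquad\LL^{U_j''}\to\LL^D.
\end{equation}
The conformal radii also converge, locally uniformly in $D$.

\subsection{Proof of Theorem~\ref{Thm:Main}}
By Proposition~\ref{Prop:Coupling}, we may take $h\sim\bP_0^{V_N,D_N}$. Write $X_N\lesssim Y_N$ on a set if the two fields can be coupled so that $X_N\le Y_N+e_N$ there, where $e_N\ge0$ and $\max_x\E e_N(x)\to0$. This relation is transitive, and it implies $\preceq$ in the limit.

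By \eqref{Equ:BL}, every field below is sub-Gaussian at each site, with variance parameter at most $C\log N$. We will use three times that, for such a variable $Y$,
\begin{equation}\label{Equ:Plus}
\E Y\le-c\log N\quad\Longrightarrow\quad\E Y_+\le N^{-c'}\ \text{ for large }N.
\end{equation}

\begin{lemma}\label{Lem:Sandwich}
Let $U'\Subset D\Subset U''$ be Jordan domains, and let $\Omega$ be a disc centered at $0$ with $V\cup U''\Subset\frac12\Omega$. There is $\varepsilon>0$ such that, uniformly in $y\in\Z^2$ with $|y|\le\varepsilon N$:
\begin{enumerate}[(i)]
\item $h\lesssim h'(\cdot-y)$ on $U_N'+y$, where $h'\sim\bP_0^{U_N',U_N'}$;
\item $h''(\cdot-y)\lesssim h$ on $V_N$, where $h''\sim\bP_0^{\Omega_N,U_N''}$.
\end{enumerate}
Moreover, if $U$ is a Jordan domain, $K\supset\overline D$ is admissible in $U$, and $b\in\R$, then
\begin{enumerate}[(i)]
\item[(iii)] $h_b\lesssim h$ on $D_N$, where $h_b\sim\bP_{b-m_N}^{U_N,K_N}$.
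\end{enumerate}
\end{lemma}

\begin{proof}
(i) Condition on $h$ outside $U'_N+y$. Lemma~\ref{Lem:Compare} gives the required coupling, and the error is the harmonic extension of $h_+$ from $\partial(U_N'+y)$. For small $\varepsilon$ this boundary is at distance at least $\varepsilon N$ from $D_N^c$. So $\E h\le-m_N+C$ on it, by Proposition~\ref{Prop:KO}. Now apply \eqref{Equ:Plus}.

(ii) The mean of $h''$ is subharmonic and non-positive. By Proposition~\ref{Prop:KO}, it is at most $-m_N+C$ on a fixed macroscopic disc inside $U_N''$. A random walk started in $(\frac23\Omega)_N$ hits this disc before leaving $\Omega_N$ with probability at least $c$. Hence $\E h''\le-c\log N$ on $(\frac23\Omega)_N$.

For small $\varepsilon$ we have $U_N''+y\supseteq D_N$. Condition on $h''(\cdot-y)$ outside $V_N$, and apply Lemma~\ref{Lem:Compare} and \eqref{Equ:Plus}.

(iii) Choose $U''$ with $D\Subset U''\Subset K$, and choose $\Omega$ so large that also $U\Subset\frac12\Omega$. By (ii), it suffices to show that $h_b\lesssim h''$ on $U_N$. Condition on $h''$ outside $U_N$. By Lemma~\ref{Lem:Compare} and \eqref{Equ:Plus}, it is enough to prove that
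\begin{equation}\label{Equ:High}
v'':=m_N+\E h''\ge c\log N\quad\text{on }\partial U_N.
\end{equation}

Lower the boundary values of $h''$ from $0$ to $-m_N$. Then $h''+m_N$ becomes a field whose density with respect to the DGFF on $\Omega_N$ is bounded uniformly in $N$, by \eqref{Equ:Input}. So $v''\ge-C\sqrt{\log N}$ everywhere.

Also, $v''$ is harmonic in $\Omega_N\setminus U_N''$ and equals $m_N$ on $\partial\Omega_N$. The exterior of $U''$ is connected and contains $\partial U$. So a random walk started on $\partial U_N$ leaves $\Omega_N$ before hitting $U_N''$ with probability at least $c$. This proves \eqref{Equ:High}.
\end{proof}

Put $\phi_N:=h+m_N$ and $v_N:=\E\phi_N$.

\emph{Tightness.} By Proposition~\ref{Prop:KO}, $v_N$ is bounded above on compact subsets of $D$. By Lemma~\ref{Lem:Sandwich}(iii) with $b=0$ and Proposition~\ref{Prop:Finite}, $\langle v_N,\rho\rangle_N$ is bounded below for every test function $\rho\ge0$. Hence
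\begin{equation}\label{Equ:L1}
\sup_N\,N^{-2}\sum_{x/N\in K_0}|v_N(x)|<\infty\qquad\text{for every compact }K_0\subset D.
\end{equation}
Together with \eqref{Equ:BL}, this shows that $\phi_N$ satisfies \eqref{Equ:Equi} uniformly in $N$. So every subsequence has a further subsequence along which $\phi_N$ converges. Let $\mu$ be such a limit.

\emph{Lower bound.} Let $U$ be a Jordan domain with $D\Subset U$, and let $K\supset\overline D$ be admissible in $U$. Lemma~\ref{Lem:Sandwich}(iii) and Proposition~\ref{Prop:Finite} give $\LL_b^{U,K}\preceq\mu$ on $D$, for every $b$. Hence
\begin{equation}\label{Equ:Lower}
\LL^U\preceq\LL_\infty^{U,K}\preceq\mu\quad\text{on }D.
\end{equation}

\emph{Upper bound.} Let $U\Subset D$ be a Jordan domain, and put $f_N:=H_{U_N}\phi_N$. The harmonic function $\E f_N$ is bounded above on $U_N$, and it is at least $v_N$ by \eqref{Equ:Sub}. By \eqref{Equ:L1} and Harnack's inequality, it is bounded on compact subsets of $U$. By \eqref{Equ:BL},
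\[
\Var f_N(x)\le G_{V_N}(x,x)-G_{U_N}(x,x),
\]
and this is also bounded on compact subsets of $U$. So the harmonic functions $f_N(\lfloor N\cdot\rfloor)$ are tight for locally uniform convergence. Passing to a further subsequence and using Skorokhod's representation, we may assume that they converge almost surely to a random harmonic function $f$.

Let $K$ be admissible in $U$. Given the values outside $U_N$, the field $h$ on $U_N$ has law $\bP_{f_N-m_N}^{U_N,U_N}$. By \eqref{Equ:Mono} this law is stochastically smaller than $\bP_{f_N-m_N}^{U_N,K_N}$. By Proposition~\ref{Prop:Finite}, $\mu$ is therefore dominated on $K$ by a mixture of the laws $\LL_f^{U,K}$. By \eqref{Equ:Max}, each of these is $\preceq\LL_\infty^{U,K}$. Letting $K\uparrow U$, we get
\begin{equation}\label{Equ:Upper}
\mu\preceq\LL^U\quad\text{on }U.
\end{equation}

Now \eqref{Equ:Lower}, \eqref{Equ:Upper} and \eqref{Equ:Cont} give $\mu=\LL^D$. \qed

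\subsection{Proof of Theorem~\ref{Thm:Mean}}
Write $v_D:=-Q\log\rad_D+\kappa_\gamma$. By Theorem~\ref{Thm:Main}, \eqref{Equ:BL} and \eqref{Equ:ContMean},
\begin{equation}\label{Equ:Weak}
\langle v_N,\rho\rangle_N\to\int v_D\,\rho\qquad\text{for all }\rho\in C_c^\infty(D).
\end{equation}
The same holds for the fields $h'$ and $h''$ of Lemma~\ref{Lem:Sandwich}, with limits $v_{U'}$ and $v_{U''}$, because they are instances of our model.

Let $x_N/N\to x\in D$, and choose $U'\ni x$. Let $\zeta\ge0$ be smooth, of unit mass, and supported in a small ball around $0$. Take expectations at $x_N$ in Lemma~\ref{Lem:Sandwich}(i) and (ii), and average over $y$ with weights proportional to $\zeta(y/N)$. By \eqref{Equ:L1} and \eqref{Equ:Weak} for $h'$ and $h''$,
\[
(v_{U''}*\zeta)(x)\le\liminf_Nv_N(x_N)\le\limsup_Nv_N(x_N)\le(v_{U'}*\zeta)(x).
\]
Shrink the support of $\zeta$, and then let $U'$ and $U''$ tend to $D$ as in \eqref{Equ:Cont}. This gives $v_N(x_N)\to v_D(x)$, which is the first assertion.

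For $\theta<\infty$ we have $p_N(x)=\E[\theta e^{\theta h(x)}]$ under $\bP_0^{V_N,D_N}$. Integration by parts in the variable $h(x)$ in \eqref{Equ:Gibbs} gives
\[
p_N(x)=\frac1{2\pi}\Delta v_N(x).
\]
For $\theta=\infty$ the same identity holds, and $p_N(x)$ arises as the boundary term at $h(x)=0$. Summation by parts, \eqref{Equ:L1} and \eqref{Equ:Weak} show that the non-negative measures in \eqref{Equ:Contact} converge to $(2\pi)^{-1}\Delta v_D\,\dd x$, where $\Delta$ is now the continuum Laplacian. Finally, $\Delta(-\log\rad_D)=4/\rad_D^2$. \qed

\subsection{Proof of Theorem~\ref{Thm:Field}(c) and (d)}
Let $U\Subset D$ be a smooth Jordan domain, and write $d(x):=\dist(x,\partial U)$.

\begin{lemma}\label{Lem:Layer}
Let $H_j$ be random harmonic functions on $U$, independent of $\Phi^U$, which converge locally uniformly to $H$ almost surely. Suppose that, uniformly in $j$,
\begin{equation}\label{Equ:Hmom}
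\E e^{\lambda H_j(x)}\le C\,d(x)^{-\lambda^2/2}\qquad(x\in U,\ 0\le\lambda\le2).
\end{equation}
Then $\int_Ue^{\gamma H}\dd M^U<\infty$ almost surely, and $\LL_{H_j}^{U,U}\to\LL_H^{U,U}$ in probability.
\end{lemma}

\begin{proof}
By Fatou's lemma, $H$ also satisfies \eqref{Equ:Hmom}. Cover $U$ by discs $S$ whose radii $r$ are dyadic and comparable to a small multiple of their distance to $\partial U$, using $O(1/r)$ discs of radius $r$. Let $s\in(0,1)$.

Map $\D$ conformally onto $U$, sending $0$ to the center of $S$. By Koebe's theorem and {\bf (K1)}, $\E M^U(S)^s\le Cr^{s\gamma Q}$. Since $e^{s\gamma H_j}$ is subharmonic, \eqref{Equ:Hmom} gives $\E\sup_Se^{s\gamma H_j}\le Cr^{-s^2\gamma^2/2}$. Therefore
\[
\E\Big(\int_{\{d<\delta\}}e^{\gamma H_j}\dd M^U\Big)^s\le C\sum_{r\le C\delta}r^{-1+s\gamma Q-s^2\gamma^2/2},
\]
and the same bound holds for $H$. Since $\gamma Q=2+\gamma^2/2$, the exponent equals $1$ at $s=1$. It is thus positive for $s$ close to $1$, and the right side tends to $0$ with $\delta$.

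It follows that $\int_Ue^{\gamma H_j}\dd M^U$ converges in probability to the finite limit $\int_Ue^{\gamma H}\dd M^U$. So the normalized densities converge in $L^1$ of the law of $\Phi^U$, in probability.
\end{proof}

Choose $K_j\uparrow D$ with $U\Subset K_1$, and $b_j\to\infty$, such that $\Psi_j\sim\LL_{b_j}^{D,K_j}$ converges to $\Psi^D$. Let $H_j$ be the harmonic part of $\Psi_j$ in $U$. By the Markov property of $\Phi^D$ and {\bf (K1)}, given $H_j$ and the field outside $\overline U$, the restriction of $\Psi_j$ to $U$ has law $\LL_{H_j}^{U,U}$.

The variable $H_j(x)$ is an $L^2$ limit of pairings of $\Psi_j$ with non-negative test functions of unit mass supported near $\partial U$. By Corollary~\ref{Cor:Finite}, its mean is at most $C$, and it is sub-Gaussian with variance parameter
\[
\log\rad_D(x)-\log\rad_U(x)\le\log(1/d(x))+C.
\]
This gives \eqref{Equ:Hmom}. Comparison with $b=0$ shows that the mean is also locally bounded below. So the $H_j$ are tight. Take a subsequential limit jointly with $\Psi_j$, and apply Skorokhod's representation and Lemma~\ref{Lem:Layer}. The conditional laws pass to the limit. Thus $\LL^D$ is a Gibbs state, with a function $H$ that satisfies \eqref{Equ:Hmom}.

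Now let $\mu$ be any Gibbs state. On $U$ it is a mixture of laws $\LL_H^{U,U}=\lim_{K\uparrow U}\LL_H^{U,K}$. By \eqref{Equ:Max}, each of these is $\preceq\LL^U$. Letting $U\uparrow D$ as in \eqref{Equ:Cont} gives $\mu\preceq\LL^D$. This proves (c).

For (d), Corollary~\ref{Cor:Finite}(i) shows that $\LL_b^{\D,\D}$ increases with $b$ and is $\preceq\LL^\D$. Let $\tilde\LL$ be its limit, and let $R>1$. On $\D$, the law $\LL^{R\D}$ is a mixture of laws $\LL_H^{\D,\D}$, where $H$ satisfies \eqref{Equ:Hmom}.

For $r<1$, the function $H_r:=H(r\,\cdot)$ satisfies the same bound. It is also a uniform limit of harmonic polynomials on $\overline\D$, so $\LL_{H_r}^{\D,\D}\preceq\tilde\LL$. Letting $r\uparrow1$ and using Lemma~\ref{Lem:Layer}, we get $\LL^{R\D}\preceq\tilde\LL\preceq\LL^\D$. Finally let $R\downarrow1$. \qed

\subsection{Proof of Theorem~\ref{Thm:Prob}}
In this subsection $h$ is the unconditioned DGFF on $V_N$.

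\emph{(Upper bound on the probability).} Put
\[
p(b):=\E\exp\Big\{-\sum_{x\in D_N}W\big(h(x)+b-m_N\big)\Big\},
\]
so that $p(m_N)=\P(R_N^*\le0)$. Let $v_b$ be $m_N$ plus the mean of $\bP_{b-m_N}^{V_N,D_N}$.

The measure $\nu:=-\Delta\chi/(2\pi)$ on $V_N$ is non-negative and has mass $\capa_N$. It is carried by the sites of $D_N$ adjacent to $D_N^c$. The Cameron--Martin formula in the direction $\chi$ gives
\begin{equation}\label{Equ:Deriv}
(\log p)'(b)=\langle\nu,v_b-b\rangle.
\end{equation}

Let $b_0$ be a large constant and let $b_0\le b\le m_N$. The function $v_b$ is subharmonic and at most $b$. By Proposition~\ref{Prop:KO} and \eqref{Equ:Incr}, it is at most $Q\log b+C$ at all sites whose distance from $D_N^c$ is at least $cN/b$.

By {\bf (A2)} there is $r_0>0$ with the following property. Every site $y$ in the support of $\nu$ is within distance $C$ of the boundary of a disc of radius $r_0N$ contained in $ND$, and the concentric disc of radius $2r_0N$ has all its lattice points in $V_N$. A random walk from $y$ leaves the larger disc before hitting the concentric disc of radius $(r_0-1/b)N$ with probability at most $C/b$. Optional stopping gives $v_b(y)\le Q\log b+C$.

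We integrate \eqref{Equ:Deriv} and use $p(b_0)\le1$:
\[
-\log p(m_N)\ge\capa_N\int_{b_0}^{m_N}(b-Q\log b-C)\,\dd b=\tfrac12\capa_N(m_N-Q\log m_N)^2-O(m_N).
\]
Since $\log m_N=\log\log N+O(1)$, this is the required bound.

\smallskip
\emph{(Lower bound on the probability).} Let $\ell_0$ be a power of $2$ within a factor $2$ of $N/\log N$. Then
\[
m_{\ell_0}=m_N-Q\log\log N+O(1).
\]
Let $d(x):=\dist_\infty(x,D_N^c)$. For a large constant $T$, to be chosen, put
\[
F:=(m_{\ell_0}+T)\chi+F_1,\qquad F_1(x):=m_{\max(d(x),\ell_0)}-m_{\ell_0}.
\]
The gradients of $\chi$ and $F_1$ have disjoint supports. The gradient of $F_1$ is at most $C/d(x)$, and it vanishes where $d(x)<\ell_0$. So $\mathcal E(F_1)\le CN/\ell_0$, and
\begin{equation}\label{Equ:Energy}
\mathcal E(F)=\capa_N(m_N-Q\log\log N)^2+O(\log N).
\end{equation}

We use the usual symmetry argument from small ball estimates. Shift $h$ by $-F$ with the Cameron--Martin formula, and bound $W(h-F)$ by $W(|h|-F)$. The resulting weight is even in $h$, so the exponential of the linear term can be replaced by its hyperbolic cosine, which is at least $1$. This gives
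\begin{equation}\label{Equ:Shift}
p(m_N)\ge e^{-\mathcal E(F)/2}\,\E\exp\Big\{-\sum_{x\in D_N}W\big(|h(x)|-F(x)\big)\Big\}.
\end{equation}
It remains to show that the last expectation is at least $e^{-C\log N}$.

Start with the dyadic squares that meet $D_N$ and have a fixed side comparable to $\varepsilon N$. Here $\varepsilon$ is small compared with $\dist(D,V^c)$. Split a square of side $\ell>\ell_0$ into four whenever it is within distance $\ell$ of $D_N^c$, keep the children that meet $D_N$, and repeat. This gives a family of trees whose leaves cover $D_N$. By {\bf (A2)}, it contains at most $C2^{-j}\log N$ squares of side $2^j\ell_0$. If $S$ is a leaf of side $\ell$, then $F\ge m_\ell+T$ on $S\cap D_N$.

Let $a_S$ be the average of $h$ over $S$. Let $S'$ be the parent of $S$, and put $a_{S'}:=0$ if $S$ is a root. On the squares considered, $G_{V_N}(x,y)=\log(N/(1+|x-y|))+O(1)$. Hence $\Var(a_S-a_{S'})\le C$. For $S$ of side $2^j\ell_0$, the event
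\[
\mathcal A_S:=\{|a_S-a_{S'}|\le2^{-j}\}
\]
therefore has probability at least $c2^{-j}$. If all these events occur, then $|a_S|\le2$ for every $S$.

For a leaf $S$ of side $\ell$, put
\[
w_S:=\exp\Big\{-\sum_{x\in S}W\big(|h(x)-a_S|+2-T-m_\ell\big)\Big\}.
\]
The expectation in \eqref{Equ:Shift} is at least $\E\big[\prod_S\mathbf 1_{\mathcal A_S}\prod_{S\text{ leaf}}w_S\big]$. Every factor is an even log-concave function of $h$. By the Gaussian correlation inequality \cite{Roy}, this is at least
\begin{equation}\label{Equ:GCI}
\prod_S\P(\mathcal A_S)\prod_{S\text{ leaf}}\E w_S.
\end{equation}
The first product is at least $\exp\{-C\sum_{j\ge0}(j+1)2^{-j}\log N\}\ge e^{-C\log N}$.

For a leaf $S$ of side $\ell$, choose $B=B_\ell(z)\subseteq V_N$ with $S\subseteq B^\circ$, and write $h=h^B+H_Bh$ on $B$. Then $|h-a_S|\le|h^B|+Y$ on $S$, where $Y:=\max_S|H_Bh-a_S|$. By Lemma~\ref{Lem:Osc}, and because the average of $h^B$ over $S$ has bounded variance, $\E Y\le C$.

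We have $W(|s|+t)\le W(s+t)+W(-s+t)$. Also, a product of numbers in $[0,1]$ is at least $1$ minus the sum of their distances to $1$. Treating the event $\{Y\le T/2\}$ and the two signs of $h^B$ as three such factors, we get
\[
\E w_S\ge1-\frac{2C}T-2\big(1-q_\ell(2-T/2)\big).
\]
By \eqref{Equ:q}, we can fix $T$ so that this is at least $1/2$ for all large $N$. There are at most $C\log N$ leaves, so \eqref{Equ:GCI} is at least $e^{-C\log N}$. Together with \eqref{Equ:Energy} and \eqref{Equ:Shift}, this completes the proof. \qed

\end{document}
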